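\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\CL}{\mathcal L}
\newcommand{\CD}{\mathcal D}
\newcommand{\CK}{\mathcal K}
\newcommand{\CP}{\mathcal P}
\newcommand{\dil}{\mathfrak d}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral projections on contact manifolds]{Sharp spectral projection and dispersive estimates for sub-Laplacians on contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\CL$ be any sub-Laplacian on a closed contact manifold of dimension $2d+1$. For $1<p\le 2\le q<\infty$ we determine the $L^p$--$L^q$ norm of the spectral projection onto $[\mu,\mu+W]$, down to windows of bounded length. On every such manifold it is comparable to $(\mu^dW)^{1/p-1/q}$. Two-sided resolvent bounds follow. We also show that the dispersive and Strichartz estimates for the wave equation on the Heisenberg group hold, for bounded times, on every closed contact manifold.
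\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $2d+1$, $d\ge1$, with a contact distribution $H\subset TM$, a smooth inner product on $H$, and a smooth positive measure $dx$. The sub-Laplacian $\CL$ is the self-adjoint operator on $L^2(M)$ determined by
\[
\langle \CL f,f\rangle=\int_M|\nabla_Hf|^2\,dx .
\]
It is hypoelliptic but not elliptic, and its spectrum is discrete. The homogeneous dimension of $M$ is $Q=2d+2$. We assume no compatibility between the metric, the measure and the contact structure. Sub-Laplacians on compact strictly pseudoconvex CR manifolds are special cases. Our subject is the norm $\|\CP_{\mu,W}\|_{p\to q}$ of the spectral projection
\[
\CP_{\mu,W}=\mathbf 1_{[\mu,\mu+W]}(\CL),\qquad 1\le W\le\mu .
\]

For the Laplacian on a closed Riemannian manifold, Sogge \cite{So} found the optimal $L^2$--$L^q$ bounds when $W=\sqrt\mu$. The sphere shows that they do not improve in general for shorter windows. For sub-Laplacians, sharp results have been obtained in the presence of symmetry. On the reduced Heisenberg group, $\CL$ acts on the $m$-th Fourier mode of the center as a rescaled twisted Laplacian, with eigenvalues $(2k+d)|m|$. Koch and Ricci \cite{KR} proved the optimal $L^2$--$L^q$ bounds for the corresponding projections. Jeong, Lee, and Ryu \cite{JLR} settled the range $1\le p\le 2\le q\le\infty$, where the bound has the form
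\begin{equation}\label{flat}
(2k+d)^{\varrho(p,q)}|m|^{d(\frac1p-\frac1q)} .
\end{equation}
Related estimates are due to M\"uller \cite{Mu} for the Heisenberg group and to Casarino \cite{Ca} and Casarino and Ciatti \cite{CC} for the complex sphere. Restriction problems on the three-dimensional Heisenberg nilmanifold are studied by Bahouri and Fischer \cite{BF}. These works rest on separation of variables, which is not available on a general contact manifold.

Our main result is the counterpart of Sogge's theorem for all closed contact manifolds.

\begin{thm}\label{main}
Let $1\le p\le2\le q\le\infty$ and $1\le W\le\mu$.
\begin{enumerate}
\item[$(i)$] If $p>1$ and $q<\infty$, then
\begin{equation}\label{est}
\|\CP_{\mu,W}\|_{p\to q}\lesssim(\mu^dW)^{\frac1p-\frac1q}.
\end{equation}
If $p=1$ or $q=\infty$, the same holds with $W+\log\mu$ in place of $W$ on the right.
\item[$(ii)$] There is a constant $W_0$, depending only on $\CL$, such that
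\[
\|\CP_{\mu,W}\|_{p\to q}\gtrsim(\mu^dW)^{\frac1p-\frac1q}\qquad\text{whenever } W\ge W_0 .
\]
\end{enumerate}
\end{thm}

In particular, an eigenfunction $u$ with eigenvalue $\mu\ge1$ satisfies
\[
\|u\|_q\lesssim\mu^{d(\frac12-\frac1q)}\|u\|_2,\qquad 2\le q<\infty .
\]
Sobolev embedding gives $d+1$ in place of $d$, and windows of the Riemannian length $\sqrt\mu$ can give only $d+\frac12$. The functions $z_1^m$ on the sphere $S^{2d+1}\subset\mathbb C^{d+1}$, which have eigenvalue $2dm$, attain the bound for all these $q$. Unlike in \cite{So}, there is no critical exponent. The extremal functions correspond to $k=0$ in \eqref{flat} and concentrate along orbits of a Reeb flow. The role of that flow in the spectral theory of $\CL$ was brought out in \cite{Me,CHT}.

When $p=1$ or $q=\infty$, the theorem is sharp for $W\ge W_0+\log\mu$. We do not determine the best factor for shorter windows, but we show that an unbounded one is needed when $(p,q)=(1,\infty)$ or $(2,\infty)$. The case $(1,\infty)$ also bounds the number of eigenvalues in a window. Such counting problems were studied in \cite{Sj,Me,Iv}, and we claim no novelty for this integrated consequence.

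Theorem \ref{main} has the following application to the resolvent.

\begin{thm}\label{resol}
Let $1<p\le2\le q<\infty$ and $\gamma:=\frac1p-\frac1q\le\frac2Q$. For $1\le W\le\mu$,
\[
\|(\CL-\mu-iW)^{-1}\|_{p\to q}\sim\mu^{d\gamma}W^{\gamma-1}.
\]
\end{thm}

Thus the resolvent is uniformly bounded exactly when $W\gtrsim\mu^{d\gamma/(1-\gamma)}$. On the Sobolev line $\gamma=2/Q$ this means $W\gtrsim\mu$. By contrast, the uniform Sobolev inequality of Kenig, Ruiz, and Sogge \cite{KRS} holds on closed Riemannian manifolds for $W\gtrsim\sqrt\mu$ \cite{DKS}.

We next turn to the wave equation. Bahouri, G\'erard, and Xu \cite{BGX} proved that waves on the Heisenberg group decay like $|t|^{-1/2}$ and that this rate is optimal. Del Hierro \cite{DH} treated groups of Heisenberg type. Martini and M\"uller \cite{MM} explain why the usual Fourier integral constructions break down for sub-Laplacians, and they raise the question of wave estimates without group symmetry. We prove the dispersive estimate in that generality for contact manifolds.

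\begin{thm}\label{wave}
Let $\psi\in C_c^\infty((0,\infty))$ and $t_0>0$. For $\lambda\ge1$ and $|t|\le t_0$,
\begin{equation}\label{disp}
\|e^{it\sqrt{\CL}}\psi(\CL/\lambda^2)\|_{1\to\infty}\lesssim\lambda^Q(1+\lambda|t|)^{-1/2}.
\end{equation}
Consequently, if $2\le q<\infty$ and $0\le\frac2r\le\frac12-\frac1q$, then
\begin{equation}\label{stri}
\|e^{it\sqrt\CL}f\|_{L^r([0,1];L^q(M))}\lesssim\big\|(1+\CL)^{\frac Q2(\frac12-\frac1q)-\frac1{2r}}f\big\|_2 .
\end{equation}
\end{thm}

The proofs use no parametrix for a propagator. They rely on the fact that the commutator of $\CL$ with a contact vector field is again a horizontal operator of order two. Two contact fields do most of the work. The first is a compactly supported extension of the vertical derivative. Its flow replaces the Fourier decomposition in the center, and it localizes an eigenfunction in a chart with a much smaller error than a cutoff function does. The second is the generator of the Heisenberg dilations. We use it as a conjugate operator in the sense of Mourre \cite{Mo} for Theorem \ref{main}, and in the manner of Klainerman's vector field method \cite{Kl} for Theorem \ref{wave}.

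Section 2 collects the commutator estimates. Sections 3 and 4 contain the upper and lower bounds of Theorem \ref{main}. Theorems \ref{resol} and \ref{wave} are proved in Sections 5 and 6.

\section{Preliminaries}

Throughout, $\mu=\lambda^2\ge1$ and $N=d+1$. Implicit constants never depend on $\mu$, $W$, $\tau$, or the base point $y$.

\subsection{Horizontal operators and contact fields}
Let $\CD^j$ be the space of finite sums of operators $fX_1\cdots X_i$, where $i\le j$, $f\in C^\infty(M)$, and the $X$'s are horizontal vector fields. Every vector field belongs to $\CD^2$. For $k\in\mathbb Z$, let $H^k$ be the space with norm
\[
\|f\|_{(k)}=\|(1+\CL/\mu)^{k/2}f\|_2,\qquad\text{and set}\quad J=(1+\CL/\mu)^{-N}.
\]
Rothschild and Stein \cite{RS} proved that $\|Pf\|_2\lesssim\|(1+\CL)^{j/2}f\|_2$ for $P\in\CD^j$. So for $k\ge0$ we have $\|f\|_{(k)}\sim\sum_{|I|\le k}\lambda^{-|I|}\|X^If\|_2$. Here $X^I$ runs over products of $|I|$ members of a fixed finite family spanning $H$. By duality and factorization,
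\begin{equation}\label{sob}
\|Pf\|_{(k)}\lesssim\lambda^j\|f\|_{(k+j)},\qquad P\in\CD^j,\ k\in\mathbb Z .
\end{equation}
In Sections 5 and 6 we also use the Littlewood--Paley inequality
\begin{equation}\label{LP}
\|f\|_q^2\lesssim\sum_{j\ge0}\|\psi_j(\CL)f\|_q^2,\qquad 2\le q<\infty,
\end{equation}
for a smooth dyadic partition of unity $\{\psi_j\}$ on $[0,\infty)$. It follows from the Gaussian heat kernel bounds \cite{JS} and the multiplier theorem in \cite{DOS}.

A vector field $Z$ is contact if its flow preserves $H$. Every vector field differs from a unique contact field by a horizontal field, and this correspondence is linear and local \cite[\S2.3]{Ge}. We call the skew-adjoint operator $Z+\frac12\operatorname{div}Z$ a \emph{contact operator} and denote it by $Z$ as well. Contact operators have the following properties.
\begin{itemize}
\item $Z\in\CD^2$ and $[Z,\CD^j]\subset\CD^j$.
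\item The unitary operators $e^{rZ}$, $|r|\le1$, are uniformly bounded on each $H^k$.
\item For real $h\in C^\infty(M)$ there is a contact operator $Z_h$ with $hZ-Z_h\in\CD^1$.
\end{itemize}
By \eqref{sob} and the resolvent identity,
\begin{equation}\label{ZJ}
\|[Z,J]f\|_{(k+2N)}\lesssim\|f\|_{(k)} .
\end{equation}
For $F\in C_c^\infty(\R)$, Duhamel's formula gives
\begin{equation}\label{duh}
[Z,F(\CL/\mu)]=\frac i{2\pi}\int\widehat F(r)\int_0^re^{i(r-r')\CL/\mu}\,[Z,\CL/\mu]\,e^{ir'\CL/\mu}\,dr'dr .
\end{equation}
This operator is bounded from $H^{k+2}$ to $H^k$. Factoring out powers of $J$ on both sides of $F(\CL/\mu)$, we see that it is bounded from $H^k$ to $H^l$ for all $k,l$.

\subsection{Local coordinates}\label{charts}
Let $\Omega$ be the standard symplectic matrix. The Heisenberg group $\G$ is $\R^{2d}\times\R$ with the law $(z,s)(z',s')=(z+z',s+s'+\frac12\langle\Omega z,z'\rangle)$. Put
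\[
T=\partial_s,\qquad X_j=\partial_{z_j}+\tfrac12(\Omega z)_jT,\qquad\widetilde X_j=X_j-(\Omega z)_jT .
\]
The $X_j$ are left-invariant and the $\widetilde X_j$ are right-invariant. Let $\dil_r(z,s)=(rz,r^2s)$, and let $B_\rho$ be the Kor\'anyi ball of radius $\rho$ about $0$. The contact field $D_y$ is the generator of $x\mapsto y\,\dil_{e^r}(y^{-1}x)$. Thus $D_0=z\cdot\nabla_z+2sT$ and $[X_j,D_y]=X_j$.

Near any point of $M$, rescale a contact form so that its volume form is a suitable constant multiple of $dx$. Darboux's theorem \cite[\S2.5]{Ge} then gives a chart in $\G$, centered at that point, in which $dx$ is Lebesgue measure and
\[
\CL=-\sum_{i,j}X_ia^{ij}X_j .
\]
The matrix $a$ is smooth, real, symmetric and positive definite. Take $\chi_0\in C_c^\infty(B_5)$ equal to $1$ on $B_4$, and define on $\G$
\[
\tilde a=a(0)+(\chi_0\circ\dil_{1/\rho})(a-a(0)).
\]
The function $\tilde a\circ\dil_\rho-a(0)$ is $O(\rho)$ in $C^2$. By scaling, $D_y\tilde a$ and $D_y^2\tilde a$ are $O(\rho)$ for $y\in B_{2\rho}$. We fix $\rho$ so small that the chart contains $B_{6\rho}$, that $\tilde a$ is uniformly positive, and that
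\begin{equation}\label{mono}
-\tilde a\le D_y\tilde a\le\tilde a,\qquad y\in B_{2\rho}.
\end{equation}
Finitely many of the balls $B_\rho$ cover $M$.

In each of these charts we cut off $T$ and $D_y$ and pass to the associated contact fields. This gives contact operators $V$ and $A_y$ on $M$, the latter smooth in $y\in B_{2\rho}$, such that
\[
\supp V\subset B_{4\rho},\qquad V=T\text{ on }B_{3\rho},\qquad A_y=D_y+d+1\text{ on }B_{5\rho}.
\]
Fix $\tau_0\ge3$ so large that $(0,s)\in B_\rho$ for $|s|\le3/\tau_0$. For $y\in B_{2\rho}$, $\tau\ge\tau_0$, and a bounded function $\kappa$ supported in $[-3,3]$, let
\[
\Lambda^\kappa_\tau f=\int\kappa(r)f\big(y\cdot(0,r/\tau)\big)\,dr .
\]

\begin{lemma}\label{bern}
We have $\|f\|_\infty\lesssim\lambda^{d+1}\|f\|_{(2N)}$ and, for $y\in B_{2\rho}$,
\begin{equation}\label{trace}
\int_{|s|\le3/\tau_0}|f(y\cdot(0,s))|^2ds\lesssim\lambda^{2d}\|f\|_{(2N)}^2 .
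\end{equation}
In particular, $|\Lambda_\tau^\kappa f|\lesssim\|\kappa\|_\infty\lambda^d\tau^{1/2}\|f\|_{(2N)}$.
\end{lemma}

\begin{proof}
Apply the Euclidean Sobolev inequality of order $N$ on $B_1$, and then translate and dilate. For $x\in B_{3\rho}$ we get
\[
|f(x)|^2\lesssim\lambda^{2d+2}\sum_{|I|\le2N}\lambda^{-2|I|}\int_{xB_{\rho/\lambda}}|X^If|^2 .
\]
This is the first assertion. A given point lies in $y(0,s)B_{\rho/\lambda}$ only for $s$ in a set of measure $O(\lambda^{-2})$, so integration in $s$ gives \eqref{trace}. The last assertion follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A positive commutator estimate}
The next lemma is proved by Mourre's differential inequality \cite{Mo}.

\begin{lemma}\label{mourre}
Let $y\in B_{2\rho}$, $W>0$, and $v\in C_c^\infty(B_{4\rho})$. If $w,A_yw\in L^2(M)$, then
\[
|\langle v,w\rangle|\lesssim(W\mu)^{-1/2}\|(\CL-\mu-iW)v\|_2\big(\|w\|_2+\|A_yw\|_2\big).
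\]
\end{lemma}

\begin{proof}
Multiplying $w$ by a cutoff, we may assume that it is supported in $B_{5\rho}$. We work on $\G$ with $A=D_y+d+1$, and normalize $\|w\|_2+\|Aw\|_2=1$. Let $\widetilde\CL$ be the self-adjoint operator of the form $\mathfrak q(f,g)=\int\sum\tilde a^{ij}X_if\,\overline{X_jg}$. Then $\widetilde\CL v=\CL v$, and
\[
\|(\widetilde\CL-\mu+iW)^{-1}w\|_2^2=W^{-1}\operatorname{Im}\langle(\widetilde\CL-\mu-iW)^{-1}w,w\rangle .
\]
So it suffices to show
\begin{equation}\label{lap}
\mu|\langle(\widetilde\CL-\mu-iW)^{-1}w,w\rangle|\lesssim1 .
\end{equation}

Give the form domain $\mathcal V$ the norm $\|f\|_{\mathcal V}^2=\mu^{-1}\mathfrak q(f,f)+\|f\|_2^2$. The unitary dilations $U_r=e^{rA}$ preserve $\mathcal V$. Let $\mathfrak b$ be the derivative of $\mathfrak q(U_r\cdot,U_r\cdot)$ at $r=0$, and let $\mathfrak b'$ be obtained from $\mathfrak b$ in the same way. The coefficient matrix of $\mathfrak b$ is $2\tilde a-D_y\tilde a$, so $\mathfrak b\ge\mathfrak q$ by \eqref{mono}. The forms $\mu^{-1}\mathfrak b$ and $\mu^{-1}\mathfrak b'$ are uniformly bounded on $\mathcal V$.

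For $0\le\epsilon\le1$ set
\[
\mathfrak t_\epsilon=\mu^{-1}(\mathfrak q-i\epsilon\mathfrak b)-(1+iW/\mu)\langle\cdot,\cdot\rangle .
\]
Taking real and imaginary parts, we find
\begin{equation}\label{coer}
\epsilon\|f\|_{\mathcal V}^2\le3|\mathfrak t_\epsilon(f,f)| .
\end{equation}
The form $\mathfrak t_0$ is also coercive, with a constant depending on $W/\mu$. Hence $\mathfrak t_\epsilon$ has an inverse $G_\epsilon:\mathcal V^*\to\mathcal V$, which is smooth in $\epsilon\in[0,1]$. Put $f=G_\epsilon w$, $f^*=G_\epsilon^*w$, and $F(\epsilon)=\langle G_\epsilon w,w\rangle$. The left side of \eqref{lap} is $|F(0)|$. By \eqref{coer},
\[
\|f\|_{\mathcal V}^2+\|f^*\|_{\mathcal V}^2\le6|F(\epsilon)|/\epsilon .
\]
In particular $|F(1)|\lesssim1$.

We have $F'(\epsilon)=i\mu^{-1}\mathfrak b(f,f^*)$. The inverse of $\mathfrak t_\epsilon(U_r\cdot,U_r\cdot)$ is $U_r^*G_\epsilon U_r$. Differentiating $\langle G_\epsilon U_rw,U_rw\rangle$ at $r=0$ therefore gives
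\[
\langle Aw,f^*\rangle+\langle f,Aw\rangle=-\mu^{-1}(\mathfrak b-i\epsilon\mathfrak b')(f,f^*).
\]
It follows that
\[
|F'|\lesssim\|f\|_2+\|f^*\|_2+\epsilon\|f\|_{\mathcal V}\|f^*\|_{\mathcal V}\lesssim\epsilon^{-1/2}(1+|F|).
\]
Gronwall's inequality yields $|F(0)|\lesssim1$.
\end{proof}

\subsection{The twisted Laplacian}\label{twisted}
For $\zeta\in\R^{2d}$ let
\[
Y_j=\partial_{\zeta_j}+\tfrac i2(\Omega\zeta)_j,\qquad\widetilde Y_j=\partial_{\zeta_j}-\tfrac i2(\Omega\zeta)_j .
\]
Every $\widetilde Y_j$ commutes with every $Y_l$, and
\begin{equation}\label{center}
\zeta=i\Omega(Y-\widetilde Y).
\end{equation}
For a constant positive definite matrix $a$, put $L_a=-\sum a^{ij}Y_iY_j$, and let $\pm ib_1,\dots,\pm ib_d$, $b_j>0$, be the eigenvalues of $a\Omega$. A linear symplectic change of variables turns $L_a$ into $\sum b_jL^{(j)}$, where $L^{(j)}$ is the twisted Laplacian in the $j$-th complex variable. The special Hermite expansion \cite[Chapter 1]{Th} gives an orthogonal decomposition $L^2(\R^{2d})=\bigoplus_{k\in\mathbb N_0^d}\CK_k$ with the following properties. They hold uniformly for $a$ in compact sets.
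\begin{enumerate}
\item[$(a)$] On $\CK_k$ we have $L_a=\nu_k:=\sum_j(2k_j+1)b_j$ and $\|g\|_\infty\lesssim\|g\|_2$.
\item[$(b)$] $Y_j$ maps $\CK_k$ into $\bigoplus_{l,\pm}\CK_{k\pm e_l}$ with norm $O(\nu_k^{1/2})$, and $\widetilde Y_j$ commutes with the projection onto $\CK_k$.
\item[$(c)$] $\CK_0$ contains $\Phi_a=e^{-\langle G_a\zeta,\zeta\rangle/4}$, where $G_a=a^{-1}(-(a\Omega)^2)^{1/2}$. The space $\mathcal E_a$ of products of $\Phi_a$ with polynomials of degree at most $3$ is invariant under $L_a$, and $\dim(\mathcal E_a\cap\CK_0)=\binom{d+3}3$.
\end{enumerate}
In the diagonalizing variables, $\Phi_a=e^{-|\zeta|^2/4}$, and $\CK_0$ consists of its square integrable holomorphic multiples.

\section{Proof of Theorem \ref{main}: Sufficiency part}

Since $\CP_{\mu,W}$ is an orthogonal projection, by duality and composition it is enough to treat $p=2$. So let $u=\CP_{\mu,W}u$ and $\|u\|_2=1$. We estimate $u$ on one of the balls $B_\rho$.

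\subsection*{Decomposition along the flow of $V$}
Choose a real even $\varphi\in C_c^\infty((-1,1))$ with $\int\varphi=0$ and $\int_0^\infty\widehat\varphi(\xi)^3\,d\xi/\xi=1$. For $\tau\ge\tau_0$ set
\[
\Theta_\tau=\int\varphi(r)e^{rV/\tau}dr,\qquad\Theta_\tau'=\int r\varphi(r)e^{rV/\tau}dr .
\]
On $B_{2\rho}$ the operator $\Theta_\tau$ is convolution in $s$ with $\varphi_\tau=\tau\varphi(\tau\,\cdot)$. Off $\supp V$ the operator $e^{rV}$ is the identity. As $\int\varphi=0$, every function $\Theta_\tau g$ is therefore supported in $\supp V$.

Both $\varphi$ and $r\varphi$ have mean zero. The spectral theorem for $V$ and the bound $\|Vg\|_2\lesssim\mu\|g\|_{(2)}$ give
\begin{equation}\label{sq}
\int_{\tau_0}^\infty\|\Theta_\tau g\|_2^2\,\frac{d\tau}\tau\lesssim\|g\|_2^2,\qquad\|\Theta_\tau g\|_2\lesssim\min(1,\mu/\tau)\|g\|_{(2)},
\end{equation}
and the same for $\Theta_\tau'$. They also give the reproducing formula
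\begin{equation}\label{cald}
u=\Theta_0u+\int_{\tau_0}^\infty\Theta_\tau^3u\,\frac{d\tau}\tau,\qquad\Theta_0=\int\eta(r)e^{rV/\tau_0}dr .
\end{equation}
Here $\widehat\eta(\xi)=\int_{|\xi|}^\infty\widehat\varphi(\xi')^3d\xi'/\xi'$ is a Schwartz function. The function $\eta$ is supported in $[-3,3]$, because $\eta=\delta_0-\int_1^\infty\varphi_\tau*\varphi_\tau*\varphi_\tau\,d\tau/\tau$.

Expand $e^{-rV}\CL e^{rV}$ to second order in $r$, and $e^{-rV}Je^{rV}$ to first order. By \eqref{sob} and \eqref{ZJ},
\begin{align}
\big\|[\CL,\Theta_\tau]g-\tau^{-1}\Theta_\tau'[\CL,V]g\big\|_2&\lesssim\mu\tau^{-2}\|g\|_{(2)},\label{comL}\\
\|[\Theta_\tau,J]g\|_{(2N)}&\lesssim\tau^{-1}\|g\|_2 .\label{comJ}
\end{align}

\begin{prop}\label{key}
There is a function $c(\tau)\ge0$ such that
\begin{equation}\label{c}
\int_{\tau_0}^\infty c(\tau)^2\,\frac{d\tau}\tau\lesssim1,\qquad c(\tau)\lesssim\min(1,\mu/\tau),
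\end{equation}
and such that, for $\tau\ge\tau_0$,
\[
\|\Theta_\tau^2u\|_2\lesssim c(\tau),\qquad\|\Theta_\tau^2u\|_{L^\infty(B_{2\rho})}\lesssim\lambda^d(1+\tau W/\mu)^{1/2}c(\tau).
\]
\end{prop}

\begin{proof}
Write $u=Ju'$. The functions $u$, $u'$, $W^{-1}(\CL-\mu)u'$, and $\mu^{-1}[\CL,V]u'$ are bounded in $H^2$. Define
\begin{align*}
c(\tau)={}&\|\Theta_\tau u\|_2+\|\Theta_\tau u'\|_2+W^{-1}\|\Theta_\tau(\CL-\mu)u'\|_2\\
&+\mu^{-1}\|\Theta_\tau'[\CL,V]u'\|_2+\min(\tau^{-1/2},\lambda/\tau).
\end{align*}
Then \eqref{c} follows from \eqref{sq}, and the $L^2$ bound is clear.

Let $v=\Theta_\tau u'\in C_c^\infty(B_{4\rho})$ and $W_\tau=W+\mu/\tau$. Since $c(\tau)\ge1/\tau$, \eqref{comL} implies
\begin{equation}\label{quasi}
\|(\CL-\mu-iW_\tau)v\|_2\lesssim W_\tau c(\tau).
\end{equation}
Fix $y\in B_{2\rho}$ and write $\Lambda=\Lambda_\tau^\varphi$. Then
\[
\Theta_\tau^2u(y)=\Lambda\Theta_\tau Ju'=\Lambda Jv+\Lambda[\Theta_\tau,J]u' .
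\]
By Lemma \ref{bern} and \eqref{comJ}, the last term is $O(\lambda^d\tau^{-1/2})$. This is acceptable, since $W\ge1$ gives
\[
\tau^{-1/2}\le(1+\tau W/\mu)^{1/2}\min(\tau^{-1/2},\lambda/\tau).
\]

By Lemma \ref{bern} we can write $\Lambda Jg=\langle g,w\rangle$ with $\|w\|_2\lesssim\lambda^d\tau^{1/2}$. On the line $s\mapsto y\cdot(0,s)$ the field $D_y$ equals $2s\partial_s$. Hence $\Lambda A_y=\Lambda_\tau^\kappa$ with $\kappa=(d+1)\varphi-2(r\varphi)'$, and for smooth $g$,
\[
|\langle A_yg,w\rangle|\le|\Lambda_\tau^\kappa Jg|+|\Lambda[J,A_y]g|\lesssim\lambda^d\tau^{1/2}\|g\|_2 .
\]
Thus $\|A_yw\|_2\lesssim\lambda^d\tau^{1/2}$ as well. Lemma \ref{mourre}, applied with $W_\tau$, and \eqref{quasi} give
\[
|\Lambda Jv|\lesssim(W_\tau\mu)^{-1/2}\,W_\tau c(\tau)\,\lambda^d\tau^{1/2}=\lambda^d(1+\tau W/\mu)^{1/2}c(\tau).\qedhere
\]
\end{proof}

\subsection*{The case $q<\infty$}
Let $\sigma=\frac12-\frac1q$. We have $\|\Theta_0u\|_2\lesssim1$, and Lemma \ref{bern} gives $|\Theta_0u|\lesssim\lambda^d$ on $B_\rho$. So $\|\Theta_0u\|_{L^q(B_\rho)}\lesssim\mu^{d\sigma}$.

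Put $g_\tau=\mathbf 1_{B_{2\rho}}\Theta_\tau^2u$. On $B_\rho$ we have $\Theta_\tau^3u=\varphi_\tau*g_\tau$, where the convolution is in $s$. By Proposition \ref{key} and H\"older's inequality,
\[
\|g_\tau\|_q\lesssim\mu^{d\sigma}(1+\tau W/\mu)^\sigma c(\tau).
\]
The square function $(\int|\varphi_\tau*g|^2d\tau/\tau)^{1/2}$ is bounded on $L^{q'}(\R)$. By duality, Minkowski's inequality, and \eqref{c},
\begin{align*}
\Big\|\int_{\tau_0}^\infty\varphi_\tau*g_\tau\,\frac{d\tau}\tau\Big\|_q^2&\lesssim\int_{\tau_0}^\infty\|g_\tau\|_q^2\,\frac{d\tau}\tau\\
&\lesssim(\mu^dW)^{2\sigma}\Big(\int_{\tau_0}^\infty c(\tau)^2\,\frac{d\tau}\tau+\int_\mu^\infty(\tau/\mu)^{2\sigma-2}\,\frac{d\tau}\tau\Big)\lesssim(\mu^dW)^{2\sigma}.
\end{align*}
In view of \eqref{cald}, this proves \eqref{est}.

\subsection*{The case $q=\infty$}
By \eqref{cald} and Proposition \ref{key},
\[
\|u\|_{L^\infty(B_\rho)}\lesssim\lambda^d+\lambda^d\int_{\tau_0}^\infty(1+\tau W/\mu)^{1/2}c(\tau)\,\frac{d\tau}\tau .
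\]
By the Cauchy--Schwarz inequality and the first bound in \eqref{c}, the range $\tau\le\mu/W$ contributes $O((\log\mu)^{1/2})$ to the integral. By the second bound, the remaining range contributes $O(W^{1/2})$. Hence $\|u\|_\infty^2\lesssim\mu^d(W+\log\mu)$, and part $(i)$ is proved.

\section{Proof of Theorem \ref{main}: Sharpness}

The lower bound comes from a Gaussian beam along a Reeb orbit. Quasimodes attached to the Reeb flow in dimension three go back to \cite{CHT}. We need only a short beam, but in all dimensions.

\begin{prop}\label{beam}
There are constants $\mu_0,C_1\ge1$ with the following property. For $\mu\ge\mu_0$ and $1\le W\le\mu$ there is $f\in C^\infty(M)$ such that
\[
\|(\CL-\mu)f\|_2\le C_1W\|f\|_2,\qquad\|f\|_r\sim(\mu^dW)^{-1/r}\quad(1\le r\le\infty).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} $(ii)$]
Let $W_0=\max(4C_1,\mu_0)$. Apply the proposition with $\mu+W/2$ and $W/(4C_1)$ in place of $\mu$ and $W$. Then $\|f-\CP_{\mu,W}f\|_2\le\frac12\|f\|_2$, so
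\[
\tfrac34\|f\|_2^2\le\langle\CP_{\mu,W}f,f\rangle\le\|\CP_{\mu,W}\|_{p\to q}\|f\|_p\|f\|_{q'} .
\]
Inserting the norms of $f$ gives the claim.
\end{proof}

\subsection*{Proof of Proposition \ref{beam}}
We use a different contact form from that in Section \ref{charts}. Given a local contact form $\alpha$, let $\pm ib_j(x)$ be the eigenvalues of $d\alpha|_H$ relative to the metric. The sum $\sum b_j$ is smooth and positive. If $\alpha$ is multiplied by a positive function, the sum is multiplied by the same function. So we can arrange that $\sum b_j\equiv1$. In Darboux coordinates for this form,
\[
\CL=-\sum a^{ij}X_iX_j+\sum c_jX_j ,
\]
and the bottom of the spectrum of $L_{a(x)}$ equals $1$ for every $x$.

On functions of the form $e^{i\mu s}\Phi(s,\lambda z)$, the field $X_j$ acts on $\Phi(s,\zeta)$ as $\lambda\big(Y_j+\frac1{2\mu}(\Omega\zeta)_j\partial_s\big)$. Expanding the coefficients at $z=0$, we see that $\CL$ acts as
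\begin{equation}\label{exp}
\mu L_0(s)+\lambda L_1(s)+\mathcal R,
\end{equation}
where $L_0(s)=L_{a(0,s)}$ and
\[
L_1=\sum_l\zeta_lE_l+\sum_jc_j(0,s)Y_j,\qquad E_l=-\sum_{i,j}\partial_{z_l}a^{ij}(0,s)Y_iY_j .
\]
The remainder $\mathcal R$ is a sum of terms $m\,\partial_\zeta^\beta$, $m\,\partial_\zeta^\beta\partial_s$, and $\mu^{-1}m\,\partial_s^2$, with coefficients satisfying $|m|\lesssim(1+|\zeta|)^4$.

Fix $s$, and let $\CK_0=\ker(L_0-1)$ and $\Phi_0=\Phi_{a(0,s)}$. We claim that
\begin{equation}\label{orth}
\langle L_1\Phi_0,\Psi\rangle=0\quad\text{for all Schwartz functions }\Psi\in\CK_0 .
\end{equation}
By \eqref{center}, $L_1$ is the sum of an odd polynomial in the $Y_j$ and of terms $E_l\widetilde Y_j$. By $(b)$ of Section \ref{twisted}, an odd polynomial in the $Y_j$ changes the parity of $k_1+\dots+k_d$. So it does not contribute to \eqref{orth}. Next, for Schwartz $\Psi\in\CK_0$ the function
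\[
z\mapsto\langle L_{a(z,s)}\Psi,\Psi\rangle-\|\Psi\|_2^2
\]
is nonnegative and vanishes at $z=0$. Hence $\langle E_l\Psi,\Psi\rangle=0$. By polarization, $\langle E_l\Psi',\Psi\rangle=0$ for all Schwartz $\Psi,\Psi'\in\CK_0$. Taking $\Psi'=\widetilde Y_j\Phi_0$ proves \eqref{orth}.

The function $L_1\Phi_0$ belongs to $\mathcal E_{a(0,s)}$, and $L_0-1$ is symmetric on this space. By \eqref{orth} we can solve $(L_0-1)\Phi_1=-L_1\Phi_0$ there. By $(c)$ the rank of $L_0-1$ on this space is independent of $s$, so $\Phi_1$ can be chosen smooth in $s$. For $\Phi=\Phi_0+\lambda^{-1}\Phi_1$ we obtain
\[
\big(\mu(L_0-1)+\lambda L_1\big)\Phi=L_1\Phi_1 .
\]

Let $\chi_1,\chi_2$ be cutoffs with small supports, equal to $1$ near $0$, and set
\[
f(z,s)=\chi_1(z)\chi_2(Ws)e^{i\mu s}\Phi(s,\lambda z).
\]
For large $\mu$ this function has the stated norms. By \eqref{exp} and $W^2/\mu\le W$, we have $|(\CL-\mu)f|\lesssim We^{-c\mu|z|^2}$ for some $c>0$, and $f$ vanishes unless $|s|\lesssim1/W$. This completes the proof. \qed

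\subsection*{The endpoint $q=\infty$}
Let $M$ be the quotient of $\G$ by a suitable lattice, and let $\CL=-\sum X_j^2$. For $m\ge1$ and $k\ge0$ there is a joint eigenspace of $\CL$ and $T$ of dimension $m^d\binom{k+d-1}{d-1}$ on which $\CL=(2k+d)m$ (see \cite{Fo}). For $\mu=n!$ the multiplicity of $\mu$ is therefore at least
\[
c\mu^d\sum_{2k+d\le n}(2k+d)^{-1}\sim\mu^d\log\log\mu .
\]
Taking the trace, we get $\|\CP_{\mu,1}\|_{1\to\infty}=\|\CP_{\mu,1}\|_{2\to\infty}^2\gtrsim\mu^d\log\log\mu$. Thus \eqref{est} can fail at these endpoints.

\section{Resolvent estimate for the sub-Laplacian}

\begin{proof}[Proof of Theorem \ref{resol}]
Write $\mathsf R=(\CL-\mu-iW)^{-1}$. If $\mu\ge2$, split $[\mu/2,3\mu/2]$ into intervals, $O(1)$ of them for each $j\ge0$, of length at most $2^jW$, on which $|x-\mu-iW|\gtrsim2^jW$. We factor each piece of $\mathsf R$ through $L^2$ and use Theorem \ref{main}. Since $\gamma<1$, this part of the spectrum contributes at most
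\[
C\sum_{j\ge0}(2^jW)^{-1}(\mu^d2^jW)^\gamma\lesssim\mu^{d\gamma}W^{\gamma-1}.
\]

On the rest of the spectrum, and on all of it if $\mu<2$, we have $|x-\mu-iW|\gtrsim x+\mu$. Lemma \ref{bern} and \eqref{LP} imply the Sobolev inequality $\|g\|_q\lesssim\|(1+\CL)^{N(\frac12-\frac1q)}g\|_2$. By this inequality and its dual, the remaining part contributes at most
\[
C\sup_{x\ge0}\frac{(1+x)^{N\gamma}}{x+\mu}\lesssim\mu^{N\gamma-1}\le\mu^{d\gamma}W^{\gamma-1}.
\]
Here we used $N\gamma\le1$ and $W\le\mu$.

For the lower bound we may assume $\mu\ge\mu_0$, since otherwise it suffices to test on constants. Let $f$ be as in Proposition \ref{beam}. Then
\[
\|f\|_2^2=\langle\mathsf Rf,(\CL-\mu+iW)f\rangle\lesssim W\|\mathsf Rf\|_2\|f\|_2 .
\]
Therefore
\[
\|\mathsf R\|_{p\to q}\|f\|_p\|f\|_{q'}\ge\operatorname{Im}\langle\mathsf Rf,f\rangle=W\|\mathsf Rf\|_2^2\gtrsim W^{-1}\|f\|_2^2 ,
\]
which gives the result.
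\end{proof}

\section{Dispersive estimate for the wave equation}

We do not approximate the wave by a wave on $\G$. Instead we show that it satisfies a few $L^2$ bounds, which imply decay by a Sobolev type inequality on $\G$.

\subsection{An inequality on the Heisenberg group}
Let $\CL_0=-\sum a^{ij}X_iX_j$, where $a$ is constant and lies in a compact set of positive definite matrices. On $\G$ we define the norms $\|\cdot\|_{(k)}$ by means of $\CL_0$. Let $A=D_0+d+1$.

\begin{lemma}\label{KS}
$(i)$ We have $\|f\|_\infty^2\lesssim\mu^d\|f\|_{(2N)}\|Tf\|_{(2N)}$.

$(ii)$ Let $f=\psi_1(\CL_0/\mu)f_0$ with $\psi_1\in C_c^\infty((0,\infty))$ and $f_0\in C_c^\infty(\G)$. Let $R\ge1$ and $\Gamma=A+iR(\CL_0/\mu)^{1/2}$. Suppose that
\begin{gather}
\|f\|_2+\lambda^{-1}\sum_j\|\widetilde X_jf\|_2+\mu^{-1}\|T\Gamma f\|_2\lesssim1,\label{h1}\\
\|\mathbf 1_{\{|T|\le\tau\}}f\|_2\lesssim(\tau/\mu)^{1/2}\quad\text{for }\tau\ge\mu/R.\label{h2}
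\end{gather}
Then $\|f\|_\infty\lesssim\lambda^{d+1}R^{-1/2}$.
\end{lemma}

\begin{proof}
Let $f^\tau(z)$ be the Fourier transform of $f$ in $s$. We treat the frequencies $\tau>0$. The others are handled by complex conjugation, which only changes the sign of $R$. Write
\[
f^\tau(z)=\tau^{d/2}h(\tau,\tau^{1/2}z),\qquad h=\sum_kh_k,\quad h_k(\tau,\cdot)\in\CK_k .
\]
The operators $\widetilde X_j$, $\CL_0$, and $A$ act on $h$ as $\tau^{1/2}\widetilde Y_j$, $\tau L_a$, and $-1-2\tau\partial_\tau$, respectively. So they respect this orthogonal decomposition.

By $(a)$ of Section \ref{twisted}, $|f^\tau(z)|\lesssim\tau^{d/2}\sum_k\|h_k(\tau)\|_2$. Also $\tau^d\sum_k(1+\tau\nu_k/\mu)^{-2N}\lesssim\mu^d$. The Cauchy--Schwarz inequality and Plancherel's theorem give $\|f(z,\cdot)\|_{L^2(\R)}\lesssim\lambda^d\|f\|_{(2N)}$. Applying this to $f$ and $Tf$ proves $(i)$.

For $(ii)$, let $f_k$ be the part of $f$ corresponding to $h_k$, and let $\tau_k=\mu/\nu_k$. Then
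\[
f_k(z,s)=\frac{\tau_k^{1+d/2}}{2\pi}\int e^{i(\tau_ksr+R\sqrt r)}g(r)\,dr,
\]
where
\[
g(r)=r^{d/2}e^{-iR\sqrt r}h_k\big(\tau_kr,(\tau_kr)^{1/2}z\big)
\]
is supported in $\supp\psi_1$. By $(a)$, $\|g\|_2\lesssim\tau_k^{-1/2}\|f_k\|_2$.

To estimate $g'$, we note that $\Gamma$ acts on $h_k(\tau_kr,\cdot)$ as $-e^{iR\sqrt r}(1+2r\partial_r)e^{-iR\sqrt r}$. This controls the derivative in the first argument of $h_k$. The derivative in the second argument produces $\zeta\cdot\nabla h_k$. By \eqref{center},
\[
\zeta\cdot\nabla=\zeta\cdot Y=\text{const}-i\sum_{j,l}\Omega_{jl}Y_j\widetilde Y_l .
\]
Hence $(a)$ and $(b)$ give $\|\zeta\cdot\nabla h_k\|_\infty\lesssim\|h_k\|_2+\nu_k^{1/2}\sum_l\|\widetilde Y_lh_k\|_2$. Since $\tau\sim\tau_k$ on the support of $h_k$, we conclude that
\[
\|g'\|_2\lesssim\tau_k^{-1/2}\nu_k\beta_k,\qquad\beta_k=\|f_k\|_2+\mu^{-1}\|T\Gamma f_k\|_2+\lambda^{-1}\sum_j\|\widetilde X_jf_k\|_2 .
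\]
By \eqref{h1}, $\sum\beta_k^2\lesssim1$.

By van der Corput's lemma, the Fourier transform of $e^{iR\sqrt r}$ times a fixed cutoff is $O(R^{-1/2})$. Moreover $\|\widehat g\|_1\lesssim(\|g\|_2\|g'\|_2)^{1/2}$. Thus
\[
\|f_k\|_\infty\lesssim\tau_k^{(d+1)/2}\min\big\{\|f_k\|_2,\ R^{-1/2}(\nu_k\beta_k\|f_k\|_2)^{1/2}\big\}.
\]
For dyadic $K$ there are $O(K^d)$ indices with $\nu_k\sim K$. If $K>R$, the first bound shows that they contribute $O(\lambda^{d+1}K^{-1/2})$. If $K\le R$, then $\sum_{\nu_k\sim K}\|f_k\|_2^2\lesssim K^{-1}$ by \eqref{h2}. The second bound and H\"older's inequality show that they contribute $O(\lambda^{d+1}R^{-1/2}K^{-1/4})$. Summing over $K$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{wave}}
By Lemma \ref{bern} and taking adjoints, we may assume $1\le R:=\lambda t\lesssim\lambda$. Choose $\psi_1\in C_c^\infty((0,\infty))$ equal to $1$ on $\supp\psi$, and a real $G\in C_c^\infty(\R)$ with $G(x)=\sqrt x$ near $\supp\psi_1$. Let $S=G(\CL/\mu)$. Fix $y\in B_\rho$ in one of the charts, and define
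\[
w(r)=\lambda^{-d-1}e^{irS}\psi(\CL/\mu)\delta_y .
\]
By Lemma \ref{bern}, $\|w(r)\|_{(k)}\lesssim1$ for every $k$. The estimate \eqref{disp} amounts to
\begin{equation}\label{goal}
\|w(R)\|_\infty\lesssim\lambda^{d+1}R^{-1/2}.
\end{equation}

We write $f=O(b)$ if $\|f\|_{(k)}\lesssim_kb$ for all $k\ge0$. We write $f=O_*(b)$ if $\lambda f=O(b)$ and $Vf=O(b)$ for the operators $V$ of all our charts. Since $V\in\CD^2$, the bound $f=O(1)$ implies $f=O_*(\mu)$. By \eqref{trace} and the one-dimensional Sobolev inequality,
\begin{equation}\label{err}
f=O_*(\lambda)\quad\Longrightarrow\quad\|f\|_\infty\lesssim\lambda^{d+1/2}\lesssim\lambda^{d+1}R^{-1/2}.
\end{equation}
For a contact operator $Z$, Duhamel's formula shows that $[Z,e^{irS}]$ has norm $O(|r|)$ on $H^k$. Similarly $[Z,e^{ir\CL/\mu}]$ has norm $O(|r|)$ from $H^{k+2}$ to $H^k$. So if $f=O_*(b)$, $P\in\CD^j$, $|r|\lesssim\lambda$, and $r'\in\R$, then
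\begin{equation}\label{stab}
Pf=O_*(\lambda^jb),\qquad e^{irS}f=O_*(b),\qquad e^{ir'\CL/\mu}f=O_*((1+|r'|)b).
\end{equation}

\subsubsection*{Concentration near $y$}
Let $h$ be real and smooth with $h(y)=0$, and let $w(r,r')=e^{ir'\CL/\mu}w(r)$. We claim that
\begin{equation}\label{conc}
hw(r,r')=O_*(\lambda(1+|r'|)),\qquad0\le r\le R .
\end{equation}
As $Vh-V_h\in\CD^1$, where $Vh$ denotes the composition with multiplication by $h$, it is enough to bound $V_hw(r,r')$. Commuting $V_h$ past the functions of $\CL$ costs $O(1+r+|r'|)$. Because $h(y)=0$, the distribution $hV\delta_y$ is a bounded multiple of $\delta_y$. So $V_h\delta_y=P\delta_y$ with $P\in\CD^1$, and this term contributes $O(\lambda)$. The claim follows.

Call an operator \emph{small at $y$} if it has the form $\sum P_ih_i+P'$, with $P_i\in\CD^2$, $P'\in\CD^1$, and $h_i(y)=0$. If $B$ is small at $y$, then \eqref{conc} and \eqref{stab} give
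\begin{equation}\label{small}
\mu^{-1}Bw(r,r')=O_*(\lambda(1+|r'|)).
\end{equation}

\subsubsection*{An almost conserved quantity}
Near $y$ we have $[\CL,A_y]-2\CL=\sum X_i(D_ya^{ij})X_j$, and $D_y$ vanishes at $y$. Hence $[\CL,A_y]-2\CL$ is small at $y$. We insert this in \eqref{duh} with $F=G$ and $Z=A_y$. The main term is $-2(\CL/\mu)G'(\CL/\mu)$, and $2xG'(x)=G(x)$ on $\supp\psi$. So \eqref{small} and \eqref{stab} give
\[
[A_y,S]w(r)=-Sw(r)+O_*(\lambda).
\]
The function $\omega(r)=(A_y+irS)w(r)$ therefore satisfies $\omega'=iS\omega+O_*(\lambda)$. Since $A_y\delta_y=-(d+1)\delta_y$, we have $\omega(0)=O(1)$. By Duhamel's formula and \eqref{stab},
\begin{equation}\label{cons}
(A_y+iRS)w(R)=O_*(\mu+R\lambda)=O_*(\mu).
\end{equation}

\subsubsection*{Passage to the group}
Write $w=w(R)$, and take $\chi\in C_c^\infty(B_{3\rho})$ equal to $1$ on $B_{2\rho}$. By \eqref{conc} and \eqref{err}, $(1-\chi)w$ satisfies the bound \eqref{goal}. Translate the chart on the left so that $y=0$, and let $\CL_0=-\sum a^{ij}(y)X_iX_j$. On $\supp\chi$ we have $V=T$ and $A_y=A$.

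For $F\in C_c^\infty(\R)$ set $E_F=F(\CL_0/\mu)\chi w-\chi F(\CL/\mu)w$. As in \eqref{duh},
\[
E_F=\frac i{2\pi\mu}\int\widehat F(r)\int_0^re^{i(r-r')\CL_0/\mu}(\CL_0\chi-\chi\CL)\,w(R,r')\,dr'dr .
\]
The operator $\CL_0\chi-\chi\CL$ is small at $y$ and supported in $\supp\chi$, and $T$ commutes with $\CL_0$. So \eqref{small} gives, on $\G$,
\begin{equation}\label{EF}
\lambda\|E_F\|_{(2N)}+\|TE_F\|_{(2N)}\lesssim\lambda .
\end{equation}
Let $f=\psi_1(\CL_0/\mu)\chi w$. Then $f-\chi w=E_{\psi_1}$, which is $O(\lambda^{d+1/2})$ in $L^\infty$ by Lemma \ref{KS} $(i)$. To prove \eqref{goal} it remains to check \eqref{h1} and \eqref{h2} for $f$.

Clearly $\|f\|_2\lesssim1$. The field $\widetilde X_j=X_j-T(\Omega z)_j$ commutes with $\CL_0$. So \eqref{conc}, with $h=\chi\cdot(\Omega z)_j$, gives $\|\widetilde X_jf\|_2\lesssim\lambda$. Next, $[A,\psi_1(\CL_0/\mu)]=-2(\CL_0/\mu)\psi_1'(\CL_0/\mu)$, and hence
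\[
\Gamma f=\psi_1(\CL_0/\mu)\big\{\chi(A_y+iRS)w+(D_0\chi)w+iRE_G\big\}-2(\CL_0/\mu)\psi_1'(\CL_0/\mu)\chi w .
\]
By \eqref{cons}, \eqref{EF}, and $w=O_*(\mu)$, we get $\|T\Gamma f\|_2\lesssim\mu$. This proves \eqref{h1}.

For \eqref{h2}, note that $\mu/R\gtrsim\lambda\gtrsim R$. After enlarging $\tau$ by a constant factor we may assume $\tau\ge\max(R,\tau_0)$. The identity $g(0)=\int_0^1g(r)\,dr-\int_0^1(1-r)g'(r)\,dr$ shows that
\[
\delta_y=\ell_0+\tau^{-1}V\ell_1,
\]
where $\ell_0$ and $\ell_1$ are the distributions $\Lambda_\tau^\kappa$ with $\kappa=\mathbf 1_{[0,1]}$ and $\kappa=(1-r)\mathbf 1_{[0,1]}$. By Lemma \ref{bern}, their $H^{-2N}$ norms are $O(\lambda^d\tau^{1/2})$. With $\mathsf F=\lambda^{-d-1}e^{iRS}\psi(\CL/\mu)$ we have
\[
\chi w=\tau^{-1}T(\chi\mathsf F\ell_1)+\chi\mathsf F\ell_0-\tau^{-1}(T\chi)\mathsf F\ell_1-\tau^{-1}\chi[V,\mathsf F]\ell_1 .
\]
The last three terms, and the function $\chi\mathsf F\ell_1$, have $L^2$ norm $O((\tau/\mu)^{1/2})$. The operator $\tau^{-1}T\mathbf 1_{\{|T|\le\tau\}}$ is a contraction, so \eqref{h2} follows. Lemma \ref{KS} $(ii)$ now gives \eqref{goal}, and with it \eqref{disp}.

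Finally we deduce \eqref{stri}. The theorem of Keel and Tao \cite[Theorem 1.2]{KT} applies to a family $U(t)$ that is uniformly bounded on $L^2$ and satisfies $\|U(t)U(t')^*\|_{1\to\infty}\lesssim(1+|t-t'|)^{-1/2}$. It gives $\|U(t)f\|_{L^r_tL^q_x}\lesssim\|f\|_2$ for $q,r\ge2$ with $\frac2r\le\frac12-\frac1q$. Rescaling time and the measure, we obtain from \eqref{disp}
\[
\|e^{it\sqrt\CL}\psi(\CL/\lambda^2)f\|_{L^r([0,1];L^q)}\lesssim\lambda^{Q(\frac12-\frac1q)-\frac1r}\|f\|_2 .
\]
The low frequencies are covered by Lemma \ref{bern}. Since $q,r\ge2$, we can sum the dyadic pieces by \eqref{LP} and Minkowski's inequality. \qed

\end{document}
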